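# Vertical decompositions of convex polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vertical decomposition cuts the cells of an arrangement into prisms, one coordinate at a time. For $N$ hyperplanes in $\mathbb R^d$, $d\ge4$, it has $O(N^{2d-4})$ prisms. The arrangement itself has only $O(N^d)$ faces, and the upper bound has long been suspected to be far from optimal. We show that its exponent is correct up to an additive constant. For every $d\ge7$ there is a single convex polytope with at most $N$ facets whose vertical decomposition has $\Omega(N^{2d-12})$ prisms. For arrangements, the bound can be made to hold in every linear coordinate system at once. We also show that vertical prisms have VC-dimension $\Theta(d^3)$, which answers a question of Ezra, Har-Peled, Kaplan and Sharir.

The decomposition resembles Dorn's description of a stratified cube by a tower of interval bundles in normal form. We construct towers in which the slope of one bundle stores a digit of the base point and a later bundle reads it.

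# Introduction

Section I.1 presents the problem, and Section I.2 a related construction. The remaining sections state the results, review earlier work and fix conventions.

## I.1 Overview

Let $P\subset\mathbb R^d$ be a convex polytope, and call the first coordinate direction vertical. Group the vertical chords of $P$ according to the facets containing their two endpoints. Each group projects onto a convex polytope in $\mathbb R^{d-1}$, which is treated in the same way. The result is the *vertical decomposition* of $P$ into prisms with at most $2d$ facets. An arrangement of hyperplanes is decomposed cell by cell.

Chazelle, Edelsbrunner, Guibas and Sharir [5] developed this scheme for algebraic surfaces in all dimensions. Its size controls the cuttings and search structures built from it. Since a prism is defined by at most $2d$ hyperplanes, the scheme also has advantages over triangulation in the linear case, for instance for point location [9].

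The recursion loses a factor $N^2$ in each dimension, one $N$ for the floor and one for the ceiling. The arrangement grows only by a factor $N$. The problem is to decide which rate is the true one. Agarwal, Ezra and Sharir [1] record the strong suspicion that the general upper bound is far from optimal for $d\ge5$, and in [2] they still list its improvement as a major open problem.

Hyperplanes look like the most favourable case. Every set in the recursion is convex, and a single cell has just $O(N^{\lfloor d/2\rfloor})$ faces. We prove that even in this case the true rate is $N^2$ per dimension.

## I.2 Towers of intervals

In his work on associative $n$-categories, Dorn [7] encodes a stratification of the cube by a tower of bundles of stratified intervals. Three features of this encoding have analogues here.

1. Removing all unnecessary subdivisions leaves a unique normal form. The vertical decomposition is a branching version of such a normal form, in which each base is normalised separately.
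2. The upper levels of a tower form a family of cubes over the remaining coordinates, and this family can be examined near one fibre. We exhibit a prism by describing a single fibre cube.
3. Disjoint strata interact through their projections. In [7] this produces the interchanger. Here it lets information pass between opposite sides of a fibre cube.

We use no theorem of [7].

## I.3 Results and conjectures

### Core results

Write $\nu$ for the number of $d$-dimensional prisms in a vertical decomposition.

**Theorem A (Polytopes).** *Let $d\ge7$, $m=d-6$ and $n\ge1$. There is a convex polytope $P\subset\mathbb R^d$ with at most $2mn+2d$ facets such that $\nu(P)\ge n^{2m}$. This bound survives every sufficiently small perturbation of the defining inequalities.*

Thus $N$ hyperplanes in general position can produce $\Omega(N^{2d-12})$ prisms within one cell. In particular, a bound $N^{d+o(1)}$ for hyperplane arrangements is false for every $d\ge13$. For a single polytope, Proposition 3.1 gives the upper bound $O(N^{2d-5})$.

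**Theorem B (All coordinate systems).** *For $d\ge7$ there is $c_d>0$ with the following property. For every large $N$ there is a set $H$ of at most $N$ hyperplanes in general position such that $\nu(TH)\ge c_dN^{2d-12}$ for all $T\in GL_d(\mathbb R)$.*

**Theorem C (VC-dimension).** *In $\mathbb R^d$ there are $\lfloor d/4\rfloor^3$ hyperplanes such that each subset of them consists of exactly those that cross some vertical prism.*

With the upper bound $O(d^3)$ of [9], this shows that the VC-dimension is $\Theta(d^3)$.

### Conjectures

We do not determine the additive constant in the exponent, and Theorem A does not exceed $N^d$ for $d\le12$. Our mechanism needs several levels before it gains anything, which suggests the following.

**Conjecture.** The vertical decomposition of $N$ hyperplanes in $\mathbb R^5$ has at most $N^{5+o(1)}$ prisms.

## I.4 Related work

### Geometry

The bound of [5] is $O(N^{2d-3+\epsilon})$ for $d\ge3$. Koltun [12] improved it to $O(N^{2d-4+\epsilon})$ for $d\ge4$. For hyperplanes in $\mathbb R^4$, Guibas, Halperin, Matoušek and Sharir [10] proved $O(N^4\log N)$, and Koltun [13] proved $\Theta(N^4)$. The resulting bound for hyperplanes in higher dimensions is $O(N^{2d-4})$; see [9]. We know of no published lower bound beyond the immediate $\Omega(N^d)$.

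Ezra, Har-Peled, Kaplan and Sharir [9] placed the VC-dimension between $1+d(d+1)/2$ and $O(d^3)$, and left its order of growth open.

### Digit extraction

Extracting successive digits of a real number is a familiar source of lower bounds. It appears for cylindrical decomposition in the work of Davenport and Heintz [6], and for the VC-dimension of neural networks in that of Bartlett, Maiorov and Meir [4]. Our task is to do it under the constraint of convexity.

Our fibre cubes are deformed cubes in the manner of Klee and Minty [11]; see also [3]. The lifting in Chapter 3 follows Koltun and Sharir [14].

## I.5 Notes to the reader

- As in [7], projections forget the *first* coordinate.
- A *form* is an affine function. A *polyhedron* is a set $\{\ell<0\text{ for all }\ell\in L\}$, where $L$ is a finite list of nonzero forms. A *polytope* is a bounded nonempty polyhedron, and its faces are those of its closure.
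- Signs $\sigma\in\{+,-\}$ are identified with $\pm1$. Constants in bounds involving $N$ may depend on $d$.
- The Summary is informal, and no proof depends on it. Theorem A needs only Chapters 1, 2 and 4.

# Summary

## S.1 Reading one digit

Put $\tau_k(y)=ky-k^2/2$. Among integers $k$, this is largest when $k$ is nearest to $y$. So the $n$ inequalities
$$x_1<1-\delta\,\tau_k(u),\qquad k=1,\dots,n,$$
make the first ceiling select a digit $k$ of $u$. To select the next digit we need $u-k$. The height of the ceiling is a concave function of $u$, and does not supply this.

We therefore tilt the ceiling, replacing $u$ by $u-\varepsilon(x_2+1)$. Suppose that $x_2$ runs from about $-1$ to about $1$. The heights at the two ends of the ceiling then differ by about $2\varepsilon\delta k$.

A supporting hyperplane sees only one of these ends. So we add the inequality $x_3>x_1-2$, which makes the third floor record the height at the end $x_2\approx1$. At the corner with $x_1$ on its ceiling and $x_2,x_3$ on their floors, we find
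$$x_1-x_3-2\approx-2\varepsilon\delta k .$$
At this corner $u-k$ is approximately the value of a fixed form. The fourth level can use that form as its input.

## S.2 Six streams

Only small variations of the floors and ceilings were involved above. Each of them can therefore select a digit of its own on a smaller scale. One reading takes three levels, and each level has a floor and a ceiling. Hence six interleaved streams of digits keep them all occupied. With six base coordinates, $m$ levels yield $2m$ independent digits.

# 1 Bands

This chapter describes one step of the recursion. Points of $\mathbb R^k$ are written $(x,x')\in\mathbb R\times\mathbb R^{k-1}$.

**Definition 1.1 (Bands).** Let $P\subset\mathbb R^k$ be a polyhedron. Let $f$ be a form on $\mathbb R^{k-1}$ or $-\infty$, and let $g$ be such a form or $+\infty$. Let $B(P;f,g)$ be the interior of the set of $x'$ over which the fibre of $P$ is the nonempty interval $(f(x'),g(x'))$. If this set is nonempty, $(f,g)$ is a *band* of $P$, with *floor* $f$, *ceiling* $g$ and *base* $B(P;f,g)$.

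**Remark 1.2 (Normal form).** There are finitely many bands. Their bases are disjoint, and their union is dense in the projection of $P$. Any open set over which both endpoints of the fibre are affine lies in one base. Thus the bases form the unique coarsest subdivision with affine endpoints.

**Definition 1.3 (Reduction).** Let $f,g$ be finite. The *reduction* of $\ell=ax+\lambda(x')$ is
$$\ell'=\lambda+\max(a,0)\,g+\min(a,0)\,f .$$
Where $f\le g$, this is the maximum of $\ell$ over $f\le x\le g$. It depends continuously on the coefficients of $\ell,f,g$.

**Lemma 1.4 (Base of a band; cf. [9]).** *Let $P$ be defined by $L$. Suppose that the graphs of $f$ and $g$ are the zero sets of members of $L$ with negative and positive $x$-coefficient, respectively. Then*
$$B(P;f,g)=\{f<g\}\cap\{\ell'<0\text{ for all }\ell\in L\text{ with }\ell'\not\equiv0\}.$$

*Proof.* Let $x'$ lie in the right-hand side, which is open. The fibre over $x'$ is contained in $(f,g)$. If $\ell'\not\equiv0$, then $\ell<0$ on $[f,g]$. If $\ell'\equiv0$, then $a\ne0$, so $\ell<0$ on $(f,g)$. Hence the fibre equals $(f,g)$.

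Conversely, every $\ell'$ is nonpositive on the open set $B(P;f,g)$. A nonzero form with this property is negative there. ∎

The hypothesis holds for every band with finite floor and ceiling. Its base is then a polyhedron defined by fewer forms than $P$. If the floor or ceiling is infinite, no member of $L$ has an $x$-coefficient of the corresponding sign, and the same description holds with that term omitted.

# 2 Towers

We now iterate the construction of bands. We then show that a tower can be verified on one fibre.

**Definition 2.1 (Towers and prisms).** A *tower of height $m$* in a polyhedron $P\subset\mathbb R^d$ is a sequence $(F_j^-,F_j^+)_{j=1}^m$ such that all the sets
$$P_1=P,\qquad P_{j+1}=B(P_j;F_j^-,F_j^+)$$
are nonempty. Here $F_j^\pm$ are functions of $x_{j+1},\dots,x_d$. A tower of height $d$ defines the *prism*
$$\{F_j^-<x_j<F_j^+\text{ for all }j\}.$$

These prisms are the $d$-dimensional cells of the usual vertical decomposition, and $\nu(P)$ is their number. For a set $H$ of hyperplanes, $\nu(H)$ is the sum of $\nu$ over the open cells of its arrangement. Every tower extends to one of height $d$. So $\nu(P)$ is at least the number of towers of any given height.

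Write points as $(x_1,\dots,x_m,u)$, with $u\in\mathbb R^{d-m}$. Once $F_i^\pm$ are given for $i<j$, let $\ell^{[j]}$ be the result of reducing $\ell$ successively in $x_1,\dots,x_{j-1}$.

**Definition 2.2 (Certificates).** Let $P$ be defined by $L$. A *certificate* consists of a point $u_0$ and members $\ell_j^\sigma\in L$, for $1\le j\le m$ and $\sigma=\pm$, subject to three conditions.

- **(C1)** Successively for $j=1,\dots,m$, the $x_j$-coefficient of $(\ell_j^\sigma)^{[j]}$ has sign $\sigma$. We define $F_j^\sigma$ by solving $(\ell_j^\sigma)^{[j]}=0$ for $x_j$.
- **(C2)** We have $F_j^-<F_j^+$ on $K_{j+1}$ for all $j$, where $K_{m+1}=\{u_0\}$ and
$$K_j=\{(x_j,z):z\in K_{j+1},\ F_j^-(z)\le x_j\le F_j^+(z)\}.$$
- **(C3)** Every other member of $L$ is negative on the *fibre cube* $K=K_1$.

By induction on $j$, every form $\ell$ satisfies
$$\ell^{[j]}(z)=\max\{\ell(x):x\in K\text{ lies over }z\}\qquad(z\in K_j).\tag{1}$$

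**Lemma 2.3 (Certificates give towers).** *The functions $F_j^\pm$ of a certificate form a tower in $P$.*

*Proof.* We claim that $P_j$ is defined by the following forms:

- the $\ell^{[j]}$, for $\ell$ as in (C3);
- the $(F_i^--F_i^+)^{[j]}$, for $i<j$;
- the $(\ell_i^\sigma)^{[j]}$, for $i\ge j$.

This is clear for $j=1$. At every stage, the forms of the first two kinds are negative on $K_j$, by (1), (C2) and (C3). Those of the third kind are nonzero, by (C1). So the only forms that reduce to zero at step $j$ are the $(\ell_j^\pm)^{[j]}$, and Lemma 1.4 gives the claim for $j+1$.

For $j=m+1$ only the first two kinds remain. Hence $u_0\in P_{m+1}$, and all the $P_j$ are nonempty. ∎

**Lemma 2.4 (Locality and stability).** *A certificate remains one if forms negative on $K$ are added to $L$. It also remains one under small perturbations of the members of $L$, and its tower varies continuously.*

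*Proof.* The first statement is immediate. Continuity of reduction shows inductively that (C1) is an open condition and that the $F_j^\sigma$ vary continuously.

If (C2) holds at all levels $i>j$, the maximum of $F_j^--F_j^+$ on $K_{j+1}$ is $(F_j^--F_j^+)^{[m+1]}(u_0)$. By downward induction, (C2) is equivalent to these $m$ numbers being negative. Given (C2), condition (C3) says that finitely many numbers $\ell^{[m+1]}(u_0)$ are negative. All these conditions are open. ∎

# 3 Convexity

This chapter contains two upper bounds. The first saves a factor $N$ for a single polytope. The second explains why our floors and ceilings have to be tilted.

We use the upper bound theorem in the following form [15], [8, Chapter 6]. A polytope in $\mathbb R^D$ with $N$ facets has $O(N^{\lfloor D/2\rfloor})$ faces, and $O(N^{\lfloor D/2\rfloor})$ incidences between faces of consecutive dimensions.

For $\ell=\sum_{j\le m}a_jx_j+\lambda(u)$, put
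$$\hat\ell(x^-,x^+,u)=\sum_{j\le m}\big(\max(a_j,0)\,x_j^++\min(a_j,0)\,x_j^-\big)+\lambda(u).$$
Let $P\subset\mathbb R^d$ be a polytope defined by $N$ forms. The $N+m$ inequalities $\hat\ell\le0$ and $x_j^-\le x_j^+$ define a closed polytope $\hat P_m\subset\mathbb R^{d+m}$. Its points are the boxes $\prod_j[x_j^-,x_j^+]\times\{u\}$ contained in $\overline P$.

**Proposition 3.1 (One polytope).** *For $d\ge4$, a polytope in $\mathbb R^d$ with $N$ facets has $\nu=O(N^{2d-5})$.*

*Proof.* Let $Q$ run over the bases of the bands $(f,g)$, and let $N_Q\le N$ be the number of facets of $Q$. By Lemma 1.4, $\overline Q$ is affinely isomorphic to the face $\{x^-=f,\ x^+=g\}$ of $\hat P_1$. Distinct bands give distinct faces, so
$$\sum_QN_Q=O(N^{\lfloor(d+1)/2\rfloor}).$$

A polygon has $\nu\le N$. For $d=3$ we get $\nu\le\sum N_Q=O(N^2)$. For $d=4$ we get $\nu=O(\sum N_Q^2)=O(N^3)$. Each further dimension costs a factor of at most $N^2$. ∎

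**Proposition 3.2 (Flat towers).** *Let $m<d$. A polytope with $N$ facets has $O(N^{d-1})$ towers of height $m$ in which every $F_j^\sigma$ depends only on $u$.*

*Proof.* In such a tower, reduction does not change the coefficients of the remaining $x_j$. The differences $F_i^--F_i^+$ involve only $u$. By Lemma 1.4, each $F_j^\sigma$ therefore comes from an original form $\ell$ with $\sigma a_j>0$ and $a_i=0$ for $j<i\le m$.

The $2m$ corresponding equations $\hat\ell=0$ are triangular in the variables $x_j^\sigma$. They define the graph $\{(F^-(u),F^+(u),u)\}$. The part of this graph over the open set $P_{m+1}$ lies in $\hat P_m$. So the graph is the affine hull of a face of $\hat P_m$, and this face determines the tower. Finally, $\lfloor(d+m)/2\rfloor\le d-1$. ∎

# 4 Digits

We now prove Theorem A. We first define the polyhedron, then compute its floors and ceilings level by level, and finally check the certificate conditions.

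## The polyhedron

**Construction 4.1 (The digit polyhedron).** Use the coordinates $x_1,\dots,x_m$, followed by six coordinates $u_j^\sigma$ with $j=1,2,3$ and $\sigma=\pm$. Put
$$X_j^\sigma=\sigma x_j-1\qquad(1\le j\le m),$$
and $X_j^\sigma=0$ for all other $j$. For $1\le j\le m$ we have $X_j^{-\sigma}=-2-X_j^\sigma$.

Set $A=10n+1$ and $\varepsilon=1/20$. Fix $\eta>0$ with
$$12\,mA^mn^2\eta^2\le 1/20 .\tag{2}$$
Let $\delta>0$ be small, and put $\delta_j=\delta\eta^j$.

Define the *decoders* and *inputs* by $Y_j^\sigma=u_j^\sigma$ for $j\le3$ and, for $1\le i\le m-3$,
$$D_i^\sigma=\frac{X_i^\sigma+X_{i+2}^{-\sigma}}{2\varepsilon\delta_i}+nX_{i+1}^{-\sigma},\qquad Y_{i+3}^\sigma=A\,(Y_i^\sigma+D_i^\sigma).$$
Thus $Y_j^\sigma$ is a form in $x_1,\dots,x_{j-1}$ and $u$.

With $\tau_k(y)=ky-k^2/2$, put
$$V_{j,k}^\sigma=X_j^\sigma+X_{j-2}^{-\sigma}+\delta_j\,\tau_k\!\big(Y_j^\sigma+\varepsilon X_{j+1}^{-\sigma}\big)$$
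for $1\le j\le m$, $1\le k\le n$ and $\sigma=\pm$. Let $P^0$ be the polyhedron on which these $2mn$ forms are negative.

We shall use that, for distinct integers $k,k'$ and $|y-k|<1/2$,
$$\tau_k(y)-\tau_{k'}(y)=(k-k')(y-k)+\tfrac12(k-k')^2>0.\tag{3}$$

**Construction 4.2 (Base points).** Let $\kappa=(k_j^\sigma)\in\{1,\dots,n\}^{2m}$ be any choice of digits. Put
$$y_j^\sigma=\sum_{r\ge0,\ j+3r\le m}A^{-r}k_{j+3r}^\sigma .$$
Then $0\le y_j^\sigma-k_j^\sigma\le1/10$ and $y_{j+3}^\sigma=A(y_j^\sigma-k_j^\sigma)$ for $j\le m$. Let $u^\kappa$ be the point with $u_j^\sigma=y_j^\sigma$ for $j\le3$. Select the forms
$$\ell_j^\sigma=V^\sigma_{j,k_j^\sigma}.$$

We will show that these data are a certificate. In the rest of the chapter, $O(\cdot)$ refers to $\delta\to0$ with $m,n,\eta$ fixed. There are finitely many $\kappa$, so one small $\delta$ will serve for all of them.

## Floors and ceilings

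**Notation 4.3 (Corners).** The *corner* of $(j,\sigma)$ is the sequence of signs $(\omega_h)_{h<j}$ given by
$$\omega_h=\begin{cases}\sigma&h\equiv j\pmod 3,\\-\sigma&\text{otherwise.}\end{cases}$$
Write $\langle\ell\rangle$ for the result of substituting $x_h=F_h^{\omega_h}$ in $\ell$, successively for $h=1,\dots,j-1$, and then putting $u=u^\kappa$.

**Lemma 4.4 (The inductive step).** *For small $\delta$, the following hold for $1\le j\le m$ and $\sigma=\pm$.*

*(a) For every $k$, the form $(V_{j,k}^\sigma)^{[j]}$ equals $\langle V_{j,k}^\sigma\rangle$ at $u=u^\kappa$.*

*(b) If $|x_j|\le2$, then $|\langle Y_j^\sigma\rangle-k_j^\sigma|\le1/5$.*

*(c) Condition (C1) holds at level $j$, and $F_j^\sigma$ depends only on $x_{j+1}$ (if $j<m$) and $u$. At $u=u^\kappa$, the equation $x_j=F_j^\sigma$ reads*
$$X_j^\sigma=-G_j^\sigma-g_j^\sigma X_{j+1}^{-\sigma},\qquad G_j^\sigma=O(\delta),\quad g_j^\sigma=\varepsilon\delta_jk_j^\sigma+O(\delta^2).\tag{4}$$

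*(d) If $j\ge3$, there is $t_j^\sigma\in[0,n^2]$ with*
$$G_j^\sigma+G_{j-2}^{-\sigma}=2g_{j-2}^{-\sigma}+\delta_jt_j^\sigma+O(\delta^2).\tag{5}$$

*Proof.* Assume the lemma for all levels $h<j$ and both signs. Then $g_h^\pm>0$, and the slope of $F_h^\pm$ in $x_{h+1}$ is $O(\delta)$. For $|x_j|\le2$, downward induction in (4) gives
$$\langle X_h^{\omega_h}\rangle=O(\delta)\qquad(1\le h<j).\tag{6}$$
In particular $|\langle X_h^\pm\rangle|\le3$ for all $h\le j$.

Let $I$ be the set of $i$ with $1\le i<j$ and $i\equiv j\pmod3$, and put $a_i=A^{(j-i)/3}$. Unwinding the two recursions gives, at $u=u^\kappa$,
$$Y_j^\sigma=y_j^\sigma+\sum_{i\in I}a_i\,(D_i^\sigma+k_i^\sigma).\tag{7}$$

*Proof of (a).* Say that a form *selects the corner* if, for each $h<j$, its $x_h$-coefficient after the first $h-1$ substitutions is zero or has sign $\omega_h$. For such a form, reduction agrees with substitution. The property is preserved by nonnegative linear combinations, and by adding forms in $x_j,x_{j+1},u$. So it suffices to check it for $X_{j-2}^{-\sigma}$ and $Y_j^\sigma$.

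The first form is zero unless $j\ge3$. In that case its $x_{j-2}$-coefficient is $-\sigma=\omega_{j-2}$. Substitution turns it into $-G_{j-2}^{-\sigma}-g_{j-2}^{-\sigma}X_{j-1}^\sigma$, whose $x_{j-1}$-coefficient has sign $-\sigma=\omega_{j-1}$.

For $Y_j^\sigma$, let $c_h$ be $\omega_h$ times its $x_h$-coefficient after $h-1$ substitutions. If $I$ is empty, all the $c_h$ vanish. Otherwise $c_h=0$ for $h<\min I$. By (7), the original form involves $X_i^\sigma$, $X_{i+1}^{-\sigma}$, $X_{i+2}^{-\sigma}$ with coefficients
$$\frac{a_i}{2\varepsilon\delta_i},\qquad na_i,\qquad\frac{a_i}{2\varepsilon\delta_i}\qquad(i\in I).$$
Substituting for $x_h$ changes only the coefficient of $x_{h+1}$ among the $x$-variables, and changes it by $O(\delta)\,c_h$. Taking $i\in I$ in increasing order, we obtain
$$c_i=\frac{a_i}{2\varepsilon\delta_i}+O(1),$$
$$c_{i+1}=na_i-c_ig_i^\sigma=a_i\Big(n-\frac{k_i^\sigma}2\Big)+O(\delta),$$
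$$c_{i+2}=\frac{a_i}{2\varepsilon\delta_i}+O(\delta).$$
All three are positive for small $\delta$.

*Proof of (b).* Let $i\in I$. By (4) and (6),
$$\langle X_i^\sigma\rangle=-G_i^\sigma+O(\delta^2),\qquad\langle X_{i+1}^{-\sigma}\rangle=O(\delta),$$
$$\langle X_{i+2}^{-\sigma}\rangle=-G_{i+2}^{-\sigma}-g_{i+2}^{-\sigma}\langle X_{i+3}^\sigma\rangle .$$
Apply (5) to $(i+2,-\sigma)$, and use $\delta_{i+2}=\eta^2\delta_i$. This gives
$$\langle D_i^\sigma\rangle=-k_i^\sigma-\frac{\eta^2}{2\varepsilon}\Big(t_{i+2}^{-\sigma}+\varepsilon k_{i+2}^{-\sigma}\langle X_{i+3}^\sigma\rangle\Big)+O(\delta).$$
Hence $|\langle D_i^\sigma\rangle+k_i^\sigma|\le12n^2\eta^2+O(\delta)$. By (2) and (7), $|\langle Y_j^\sigma\rangle-y_j^\sigma|\le1/20+O(\delta)$. Since $|y_j^\sigma-k_j^\sigma|\le1/10$, part (b) follows.

*Proof of (c).* Write $k=k_j^\sigma$. The form $\ell_j^\sigma$ and all the earlier substitutions involve no $x_h$ with $h>j+1$. By (a), at $u=u^\kappa$,
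$$(\ell_j^\sigma)^{[j]}=X_j^\sigma+\varepsilon\delta_jk\,X_{j+1}^{-\sigma}+R(x_j),\qquad R=\langle X_{j-2}^{-\sigma}\rangle+\delta_j\tau_k\big(\langle Y_j^\sigma\rangle\big).$$
By (6) and (b), the affine function $R$ is $O(\delta)$ on $[-2,2]$. So $R(x_j)=R(\sigma)+\rho X_j^\sigma$ with $\rho=O(\delta)$.

The $x_j$-coefficient of $(\ell_j^\sigma)^{[j]}$ is therefore $\sigma(1+\rho)$, which proves (C1). Equation (4) holds with
$$G_j^\sigma=\frac{R(\sigma)}{1+\rho},\qquad g_j^\sigma=\frac{\varepsilon\delta_jk}{1+\rho}.$$

*Proof of (d).* Since $\omega_{j-1}=-\sigma$, we have $\langle X_{j-1}^\sigma\rangle=-2+O(\delta)$. Hence
$$\langle X_{j-2}^{-\sigma}\rangle=-G_{j-2}^{-\sigma}+2g_{j-2}^{-\sigma}+O(\delta^2).$$
Let $t_j^\sigma$ be the value of $\tau_k(\langle Y_j^\sigma\rangle)$ at $x_j=\sigma$. By (b) it lies within $k/5$ of $k^2/2$, and so in $[0,n^2]$. Now (5) follows from $G_j^\sigma=R(\sigma)+O(\delta^2)$. ∎

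## Counting towers

*Proof of Theorem A.* Fix $\kappa$. Lemma 4.4 gives (C1).

By (4), $F_j^\sigma=\sigma+O(\delta)$ when $u=u^\kappa$ and $|x_{j+1}|\le2$. Downward induction gives (C2), and shows that the fibre cube $K^\kappa$ lies in $[-2,2]^m\times\{u^\kappa\}$.

For (C3), let $k\ne k_j^\sigma$. On $K_j^\kappa$, part (b) of the lemma gives
$$\big|\langle Y_j^\sigma\rangle+\varepsilon X_{j+1}^{-\sigma}-k_j^\sigma\big|\le\tfrac15+\tfrac3{20}<\tfrac12 .$$
By part (a) and (3),
$$(V_{j,k}^\sigma)^{[j]}<(\ell_j^\sigma)^{[j]}\le0\qquad\text{on }K_j^\kappa.\tag{8}$$
So $V_{j,k}^\sigma<0$ on $K^\kappa$, by (1). Lemma 2.3 now gives a tower of height $m$ for each $\kappa$.

These towers are distinct. Suppose that $\kappa$ and $\tilde\kappa$ first differ at level $j$, and that $k=\tilde k_j^\sigma\ne k_j^\sigma$. Their floors and ceilings at the earlier levels agree. If their functions $F_j^\sigma$ also agreed, then $(V_{j,k}^\sigma)^{[j]}$ would vanish on the face $x_j=F_j^\sigma$ of $K_j^\kappa$. This contradicts (8).

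Let $P$ be the intersection of $P^0$ with an open cube containing all the $K^\kappa$. It has at most $2mn+2d$ facets. By Lemma 2.4, it and its small perturbations have $n^{2m}$ distinct towers of height $m$. ∎

# 5 Coordinates

The polytope of Chapter 4 is adapted to one coordinate system. We now stretch it so that it works for most coordinate systems, and combine $d!$ copies to cover the rest.

Call a matrix *upper triangular* if the new coordinate $x_j$ depends only on $x_j,\dots,x_d$. An invertible map of this kind carries bands to bands at every level. Hence it preserves $\nu$, as do translations.

*Proof of Theorem B.* Let $H_0$ be the list of hyperplanes defining $P$. By Lemma 2.4 there are an open neighbourhood $\mathcal W$ of $H_0$ and a closed ball $\Omega$ such that
$$\nu(H'\cup H'')\ge n^{2m}\quad\text{if }H'\in\mathcal W\text{ and every member of }H''\text{ misses }\Omega.\tag{9}$$
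Indeed, take $\Omega$ to contain all the perturbed fibre cubes, and write the members of $H''$ as zero sets of forms negative on $\Omega$.

Apply Gaussian elimination with partial pivoting to $T^{-1}$. It shows that every $T\in GL_d(\mathbb R)$ can be written as
$$T=UM\Pi .$$
Here $U$ is upper triangular, $\Pi$ is a permutation matrix, and $M$ lies in a fixed compact set $\mathcal M$ of lower unitriangular matrices.

Let $\Delta=\operatorname{diag}(t,t^2,\dots,t^d)$. As $t\to\infty$, the matrices $E_M=\Delta^{-1}M\Delta$ tend to the identity, uniformly for $M\in\mathcal M$. Fix $t$ so that $E_MH_0\in\mathcal W$ for all $M\in\mathcal M$. Put
$$H_\Pi=\Pi^{-1}\Delta H_0,\qquad S_{M,\Pi}=\Delta^{-1}M\Pi .$$
Then $S_{M,\Pi}H_\Pi=E_MH_0$. By compactness, all the sets $S_{M,\Pi}^{-1}\Omega$ lie in one closed ball $\Omega'$.

Choose vectors $v_\Pi$ such that no difference of two of them is parallel to a hyperplane in any of the $H_\Pi$. After scaling these vectors up, the hyperplanes of $H_{\Pi'}+v_{\Pi'}$ miss $\Omega'+v_\Pi$ whenever $\Pi'\ne\Pi$. Let
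$$H=\bigcup_\Pi\,(H_\Pi+v_\Pi).$$

Given $T=UM\Pi$, the map $x\mapsto S_{M,\Pi}(x-v_\Pi)$ differs from $T$ by a translation and the upper triangular map $U\Delta$. It carries $H$ to $E_MH_0$ together with hyperplanes that miss $\Omega$. By (9), $\nu(TH)\ge n^{2m}$.

The conditions used are open and $\mathcal M$ is compact, so $H$ may be perturbed into general position. It has at most $d!\,(2mn+2d)$ members. Take the largest $n$ for which this is at most $N$. ∎

# 6 Shattering

So far the hyperplanes were fixed and the digits lay in the base point. In this chapter the digits lie in the slopes of the prism, and hyperplanes read them.

As in [9], a *vertical prism* is a set $\{F_j^-<x_j<F_j^+\text{ for all }j\}$, with $F_j^\pm$ affine in the later coordinates. A hyperplane *crosses* it if it meets this open set.

*Proof of Theorem C.* Let $q=\lfloor d/4\rfloor\ge1$. Taking a product with a cube, we may assume $d=4q$. Order the coordinates as
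$$\alpha_1,\dots,\alpha_q,\ \beta_1,\dots,\beta_q,\ \gamma_1,\dots,\gamma_q,\ z_1,\dots,z_q,$$
and put $z_{q+1}=0$. For parameters $w_{pr}\in(0,2)$ and $c_{pr}\in(0,3)$, consider the prism $Z$ given by
$$\sum_r(w_{pr}\beta_r+c_{pr}\gamma_r)<\alpha_p<1,\qquad z_1-1<\beta_r<0,$$
$$-1<\gamma_r<0,\qquad|z_j|<8^{-j}+2z_{j+1}.$$
Downward induction gives $|z_j|\le2\cdot8^{-j}$ on $\overline Z$. So every floor lies strictly below its ceiling over the whole closed base.

For $1\le p,r\le q$, put
$$\ell_{pr}=\alpha_p-3\sum_{r'\ne r}(\beta_{r'}+\gamma_{r'})-z_1+z_2+\dots+z_q+3 .$$
We minimise $\ell_{pr}$ over $\overline Z$, one coordinate at a time. First $\alpha_p$ goes to its floor. Then $\beta_r$ and $\gamma_r$ have positive coefficients and go to their floors. The other $\beta_{r'}$ and $\gamma_{r'}$ have negative coefficients and go to $0$.

When its turn comes, $z_j$ has coefficient $a_j$, where
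$$a_1=w_{pr}-1,\qquad a_{j+1}=1-2|a_j| .$$
The minimum is therefore
$$3-w_{pr}-c_{pr}-\sum_j8^{-j}|a_j|.\tag{10}$$
If no $a_j$ vanishes, it is attained at a point where each $z_j$ is nonzero and has the sign opposite to that of $a_j$.

Every sign sequence $s_1,\dots,s_q$ occurs as the signs of the $a_j$. To see this, put $a_q=s_q/2$ and $a_j=s_j(1-a_{j+1})/2$ for $j<q$. Then $0<|a_j|<1$, and we take $w_{pr}=1+a_1$. Next choose $c_{pr}$ to make (10) vanish; this value lies in $(0,3)$. These choices can be made independently for all pairs $(p,r)$.

Now consider the $q^3$ hyperplanes
$$h_{prj}=\{\ell_{pr}+\theta z_j=0\}.$$
Choose $\theta>0$ so small that, for each of the $2^q$ sign sequences, the extra term changes none of the signs met in the minimisation. The same point is then a minimiser, and the minimum is $\theta z_j$. This is negative if $s_j=+$, and positive if $s_j=-$.

Each of these forms takes the value $3$ at the origin, which lies in $\overline Z$. Hence $h_{prj}$ crosses $Z$ exactly when the $j$th sign chosen for $(p,r)$ is $+$. The hyperplanes do not depend on the chosen signs, so every subset is realised. ∎

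# Conclusion and future work

Let $e(d)$ be the infimum of the exponents $e$ such that polytopes in $\mathbb R^d$ with $N$ facets have $\nu=O(N^e)$. The recursion gives $e(d+1)\le e(d)+2$, so $2d-e(d)$ is nondecreasing. By Theorem A and Proposition 3.1 it converges, and its limit lies between $5$ and $12$. For whole arrangements with $d\ge7$, the exponent lies between $2d-12$ and $2d-4$.

It remains to find these additive constants, and the first dimension in which hyperplanes give more than $N^{d+o(1)}$ prisms. That dimension lies between $5$ and $13$. The constant $12$ comes from the three levels needed to read a digit, so a faster reading would be a natural way to improve it.
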